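\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sK}{\mathsf K}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\allowdisplaybreaks[1]

\begin{document}
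\title[Defocusing cubic fractional Schr\"odinger equations]{Well-posedness below the Galilean threshold for the defocusing cubic fractional Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation with dispersion of order $1<\al<2$ on the line and on the circle. For every $\al$ we prove well-posedness strictly below the exponent $\frac{2-\al}4$, at which the contraction method stops. For $\al>\frac32$ the equation is globally well-posed in $L^2$. This is optimal on the circle, and on the line we reach all $s>-\frac{2\al-3}7$. For $\al\le\frac32$ we obtain local well-posedness for $s>\frac{3-2\al}4$. The proof compares each frequency block with a flow of the Zakharov--Shabat hierarchy. We show that the $L^2$ Lipschitz constants of these flows grow at most linearly in time, even under small forcing.
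\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem
\begin{equation}\label{eq}
i\partial_tu+(-\Delta)^{\al/2}u=\gamma|u|^2u,\qquad u(0)=\phi\in H^s(\M),
\end{equation}
where $1<\al<2$ and $\M$ is $\R$ or $\T=\R/2\pi\mathbb Z$. Smooth solutions conserve the mass $\int|u|^2$ and the energy $\frac12\int||D|^{\al/2}u|^2-\frac\gamma4\int|u|^4$. We take the defocusing sign $\gamma<0$. The energy then controls the $L^\infty$ norm, so data in $H^\infty$ have global smooth solutions.

\subsubsection*{Well-posedness}
Cho, Hwang, Kwon and Lee \cite{chkl} proved local well-posedness on $\R$ and $\T$, for both signs of $\gamma$, when $s\ge\frac{2-\al}4$. The periodic case without the endpoint is due to Demirbas, Erdo\u gan and Tzirakis \cite{det}. Megretski and Skouloudis \cite{ms} made the periodic defocusing result global for $s\ge\frac{2-\al}4$.

No contraction argument can go lower. Below this exponent the solution map is not $C^3$ \cite{ms,ppw}, and on the line it is not uniformly continuous in a range of $s$ containing $0$ \cite{chkl}. In particular, as observed in \cite{chkl}, the trilinear estimate behind the $L^2(\R)$ result announced in \cite{gh} is false. These obstructions do not exclude continuity of the flow. Norm inflation is known at certain negative regularities \cite{cp}. For stronger dispersion, $\al>2$, see \cite{bllz}. Global bounds for small solutions of related non-integrable defocusing flows are obtained in \cite{it,imt}.

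We show that the defocusing flow extends below $\frac{2-\al}4$. Put
\[
s_\al=\frac{3-2\al}4\quad\text{if }\al\le\tfrac32,\qquad s_\al=\frac{3-2\al}7\quad\text{if }\al>\tfrac32 .
\]
Then $s_\al<\frac{2-\al}4$ for all $1<\al<2$.

\begin{thm}\label{main}
Let $1<\al<2$, $\gamma<0$ and $s>s_\al$. If $\M=\T$, assume also $s\ge0$. For every $R>0$ there is $T>0$ such that the solution map of \eqref{eq} on $H^\infty$ data has a unique continuous extension
\[
\{\phi\in H^s(\M):\|\phi\|_{H^s}<R\}\longrightarrow C([-T,T];H^s(\M)).
\]
If $\al>\frac32$, then $T$ is arbitrary. In particular, for $\frac32<\al<2$ the problem is globally well-posed in $L^2(\T)$, and in $H^s(\R)$ for all $s>-\frac{2\al-3}7$.
\end{thm}

The limits solve \eqref{eq} in the sense of distributions, with the nonlinearity defined as $\lim_K|P_{\le K}u|^2P_{\le K}u$. Uniqueness is meant among limits of smooth solutions.

Here is the idea in the case $s=0$. At frequency $N$, the unit time interval contains about $N^{2-\al}$ intervals on which the equation is perturbative. Iteration therefore gives an exponentially large Lipschitz constant. We show instead that, after a normal form, a block of frequencies near $N$ follows an integrable flow up to a forcing of relative size about $N^{1-\al}$. The integrable flow amplifies perturbations by at most $N^{2-\al}$ (Proposition \ref{stab}). The product $N^{3-2\al}$ is small when $\al>\frac32$. The defocusing sign enters through the self-adjointness of the Lax operator.

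Several of our tools come from earlier work. The Lax operator is that of Zakharov and Shabat \cite{zs}. Generating the hierarchy by triangular truncation is the classical $r$-matrix construction \cite{sts}, and the Green's function identities are used as in \cite{hkv}. Reduction to an integrable hierarchy by a nonlocal normal form goes back to Kodama \cite{kod}, and our division of symbols is close to that of \cite{it}. Frequency dependent time scales are taken from \cite{bgt,ikt,kt}.

\subsubsection*{Ill-posedness}
On the circle the condition $s\ge0$ cannot be removed. The reason is the same as for the cubic NLS \cite{cct,mol}, and it gives the exact range.

\begin{thm}\label{ill}
Let $\frac32<\al<2$ and $\gamma<0$. The solution map of \eqref{eq} extends continuously to $H^s(\T)$ if and only if $s\ge0$.
\end{thm}

We do not decide whether \eqref{eq} is well-posed in $L^2$ when $\al\le\frac32$, and we do not claim that $s_\al$ is optimal.

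\subsubsection*{Organization of the paper}
Section 2 sets up the function spaces. Section 3 contains trilinear estimates and a priori bounds. The integrable flows are studied in Section 4, and the normal form in Section 5. Theorems \ref{main} and \ref{ill} are proved in Sections 6 and 7.

\section{Notations and Preliminaries}

Replacing $u$ by a multiple of $\bar u$, we consider $i\partial_tu=a(D)u+|u|^2u$ with $a(\xi)=|\xi|^\al$. By time reversal it suffices to treat $t\ge0$.

\subsection*{Symbols}
Let $T_m(f_1,f_2,f_3)$ be the trilinear multiplier with symbol $m$, normalized by $T_1=f_1\bar f_2f_3$. Its output frequency is $\xi_4=\xi_1-\xi_2+\xi_3$. We write $T_m(u)=T_m(u,u,u)$ and
\[
k=\xi_1-\xi_2,\qquad k'=\xi_3-\xi_2,\qquad V=\max_{i,j}|a'(\xi_i)-a'(\xi_j)|.
\]
We call $a'(\xi)$ the velocity of $\xi$, and we call a quadruple resonant if $kk'=0$. For a function $\varphi$ put
\[
\Omega_\varphi=\varphi(\xi_4)-\varphi(\xi_3)+\varphi(\xi_2)-\varphi(\xi_1)=kk'c_\varphi,\qquad
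c_\varphi=\int_0^1\!\!\int_0^1\varphi''(\xi_2+\theta k+\theta'k')\,d\theta\,d\theta'.
\]
With $K_0=\max|\xi_j|$, we have
\begin{equation}\label{res}
c_a\sim K_0^{\al-2},\qquad V\sim K_0^{\al-2}(|k|+|k'|),\qquad|\Omega_a|\sim V\min(|k|,|k'|).
\end{equation}

On $\T$ we multiply $u$ by $\exp(\frac{it}\pi\|u\|_2^2)$, which is harmless for $s\ge0$. The nonlinearity then becomes $T_\rho(u)$, where $\rho=1-\one_{k=0}-\one_{k'=0}$. On $\R$ we have $\rho=1$ almost everywhere. A smooth solution on $[0,T]$ is always extended to $t\in\R$ by the linear flow, so that
\[
(i\partial_t-a(D))u=\cN(u):=\one_{[0,T]}T_\rho(u).
\]

\subsection*{Parameters}
Let $\sigma=\min(s,0)$. Put $s_0=\sigma$ if $\al>\frac32$, and $s_0=\min(s,\frac{2-\al}4)$ otherwise. The hypothesis $s>s_\al$ gives
\[
10\ep:=2\al-3+4s_0+3\sigma>0.
\]
Also $10\ep<1$. For $K\ge1$ set
\begin{equation}\label{tau}
\tau_K=K^{1-\al-3\sigma+\ep},\qquad\Lambda_K=K^{2-\al-4s_0}\ge1,\qquad\text{so that}\quad\tau_K\Lambda_K=K^{-9\ep}.
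\end{equation}
Let $b=\frac12+\nu$ with $0<\nu\ll\ep$. We write $K^+$ for any factor $K^{C\nu}$. It absorbs logarithms, and $\nu$ is so small that $K^+\le K^{\ep/100}$ at each occurrence.

\subsection*{Function spaces}
Let $\widetilde f$ be the space-time Fourier transform, and let $\lambda$ be the modulation, that is, the time frequency plus $a(\xi)$. Define
\[
\|f\|_{X_K^{b'}}=\tau_K^{-1/2}\|\la\tau_K\lambda\ra^{b'}\widetilde f\|_{L^2},\qquad X_K=X_K^b,\qquad\|F\|_{Y_K}=\tau_K\|F\|_{X_K^{b-1}}.
\]
Tile the time axis by intervals $J$ of length $\tau_K$, called $K$-cells. Fix a smooth partition of unity $\chi_J$ adapted to them, and adapted bumps $\psi_J$ equal to $1$ on $\operatorname{supp}\chi_J$. Put $\|f\|_{(K)}=\sup_J\|\psi_Jf\|_{X_K}$.

We use the following standard facts, which are rescaled forms of those in \cite[\S2.6]{tao}. We have $X_K\subset L^\infty L^2$ and $\|F\|_{Y_K}\le\tau_K^{1/2}\|F\|_{L^2_{t,x}}$. The dual of $Y_K$ is $X_K^{1-b}$. Indicators of time intervals are bounded multipliers on $Y_K$. If $K\le H$ and $J$ is an $H$-cell, multiplication by $\chi_J$ or $\psi_J$ maps $X_K$ and $X_H$ into each other with norm $O(H^+)$, and the same holds for $Y_K$ and $Y_H$. Finally,
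\begin{gather}
\Big\|\psi_J\int_0^te^{-i(t-t')a(D)}\chi_JF\,dt'\Big\|_{X_K}\ls\|\chi_JF\|_{Y_K},\label{duh}\\
\|f\|_{(K)}\ls\|f\|_{L^\infty L^2}+\sup_J\|\chi_J(i\partial_t-a(D))f\|_{Y_K}.\label{lin}
\end{gather}

Given a dyadic $N_0\ge1$, let $1=\sum_{K\ge N_0}P_K$ be a smooth dyadic partition in which $P_{N_0}$ contains all lower frequencies. Set
\[
\|u\|_{F^r}=\sup_{K\ge N_0}K^r\|P_Ku\|_{(K)}.
\]
We take $N_0=1$, except that $N_0$ may be arbitrary when $\al>\frac32$.

\begin{lem}\label{str}
Let $K\le H$, and let $f,g$ have frequencies $O(K)$. Then
\[
\|f\|_{L^4L^\infty}\ls K^{\frac{2-\al+\ep}4}\|f\|_{X_H},\qquad\|f\|_{L^6_{t,x}}\ls K^{\frac{2-\al+\ep}6}\|f\|_{X_H}.
\]
The part of $fg$ or $f\bar g$ in which the two velocities differ by at least $v$ has $L^2_{t,x}$ norm $\ls K^{\ep/2}v^{-1/2}\|f\|_{X_H}\|g\|_{X_H}$.
\end{lem}

\begin{proof}
By transference and summation over cells, it suffices to treat free solutions on an interval of length $\tau_K$. By van der Corput's lemma for integrals or sums, the kernel at dyadic frequency $K'$ is $O(K'^{1-\al/2}|t|^{-1/2})$. This holds for all $t$ on $\R$, and for $|t|\le K'^{1-\al}$ on $\T$. On $\T$ we have $\tau_K=K^\ep K^{1-\al}$. So $TT^*$ gives the first bound, and interpolation with $L^\infty L^2$ gives the second.

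For the product, fix the output frequency. The time frequency is a function of one input frequency, with derivative at least $v$ in modulus on a bounded number of intervals. Cauchy--Schwarz gives the constant $v^{-1/2}$ on $\R$ and $(\tau_K+v^{-1})^{1/2}$ on $\T$. Since we may assume $v\ls K^{\al-1}$, this proves the claim.
\end{proof}

\section{Trilinear Estimates}

Our norms depend only on $|\widetilde f|$. So in proving multilinear estimates we may assume $\widetilde f_j\ge0$ and replace each symbol by a majorant.

\begin{lem}\label{tri}
Let $K\le H$, and let $m$ be supported where all $|\xi_j|\ls K$. Write $T_m=T_m(f_1,f_2,f_3)$ and $\mathsf P=\prod_j\|f_j\|_{X_H}$.
\begin{enumerate}
\item[(i)] If $|m|\le V\one_{kk'\ne0}$, then $\|T_m\|_{Y_H}\ls K^{\ep/2}H^+\mathsf P$.
\item[(ii)] If $|m|\le|k|^{-1}\one_{|k|\ge H^{-20/\ep}}$, then $\|T_m\|_{X_H}\ls K^{\ep/2}H^+\mathsf P$. The same holds if the output and any one input are measured in $Y_H$.
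\item[(iii)] If $|m|\le\one_{|\xi_4|\ls K_1}$ with $1\le K_1\le K$, then $\|T_m\|_{L^2_{t,x}}\ls K^{\ep/2}K_1^{1-\al/2}\mathsf P$.
\item[(iv)] If $|m|\le1$ and two inputs have frequencies $O(K_1)$ and $O(K_2)$, then
$\|T_m\|_{Y_H}\ls\tau_H^{1/2}\|T_m\|_{L^2_{t,x}}\ls\tau_H^{1/2}(K_1K_2)^{\frac{2-\al+\ep}4}\mathsf P$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (iv) follows from H\"older's inequality and Lemma \ref{str}. In (iii), use the $L^6$ bound when all inputs have frequency $O(K_1)$. When the largest frequency is $K_0\gg K_1$, two inputs have velocities $\gtrsim K_0^{\al-1}$ apart. The bilinear estimate and Bernstein's inequality from $L^1_x$ to $L^2_x$ then give $K^{\ep/2}K_1^{1/2}K_0^{(1-\al)/2}$, which we sum over $K_0$.

For (i), test against $f_4\in X_H^{1-b}$. Modulations of $f_4$ above $H^{20}$ are negligible by (iv). So we may take $f_4\in X_H$ at a cost $H^+$. By symmetry assume $|k|\le|k'|$. The region $|k|\le H^{-10}$ is negligible by Cauchy--Schwarz at fixed time. There remain $O(\log^2(2+H))$ regions of the form $|k|\sim r$, $V\sim v$.

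In such a region, localize $\xi_1,\xi_2$ to one interval of length $O(r)$ and $\xi_3,\xi_4$ to another. These localizations are summed by Cauchy--Schwarz. By \eqref{res}, some $f_j$ has modulation $\gtrsim vr$, and its $L^2_{t,x}$ norm gains $(vr)^{-1/2}$. One of the pairs $(f_2,f_3)$, $(f_1,f_4)$ does not contain this function, and its velocities are $\gtrsim v$ apart. Put the remaining function in $L^\infty_{t,x}$. The resulting bound is
\[
v\cdot(vr)^{-1/2}\cdot K^{\ep/2}v^{-1/2}\cdot r^{1/2}=K^{\ep/2}.
\]

For (ii), by duality it suffices to bound the output in $X_H^{b'}$ with one input in $X_H^{b'}$, for $b'=b$ and $b'=1-b$. At fixed time, Cauchy--Schwarz gives $\|T_m\|_2\ls\log(2+H)\prod\|f_j\|_2$. Together with Sobolev embedding and H\"older's inequality in time, this handles the region $\la\tau_H\lambda_4\ra\ls\max_{j\le3}\la\tau_H\lambda_j\ra$. In the remaining region $|\lambda_4|\sim|\Omega_a|\ls|k|V$, and all modulations are $O(H^2)$. So $b'$ may be replaced by $b$ at a cost $H^+$. Since $\la\tau_H\lambda_4\ra^b\ls\tau_H|k|V\la\tau_H\lambda_4\ra^{b-1}$, part (i) applies.
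\end{proof}

\begin{prop}\label{apr}
Let $N\ge N_0$, $r\ge\sigma$, and let $J$ be an $N$-cell. Then
\begin{align}
\|\chi_JP_N\cN(u)\|_{Y_N}&\ls N^{-r-\ep/3}\|u\|_{F^{s_0}}^2\|u\|_{F^r},\label{a}\\
\|\chi_JP_N(\cN(u)-\cN(u'))\|_{Y_N}&\ls N^{-\sigma-\ep/3}(\|u\|_{F^{s_0}}+\|u'\|_{F^{s_0}})^2\|u-u'\|_{F^\sigma}.\label{b}
\end{align}
For a smooth solution,
\begin{equation}\label{c}
\big|\|P_Nu(t)\|_2^2-\|P_Nu(0)\|_2^2\big|\ls(1+T)N^{-2r-\ep/3}\|u\|_{F^{s_0}}^2\|u\|_{F^r}^2.
\end{equation}
If $N_0=1$ and $N$ is fixed, the three constants tend to $0$ as $T\to0$.
\end{prop}

\begin{proof}
Let $\cN_K$ be the part of $\cN$ whose largest frequency is $\sim K$, with $K\gg N$. For output frequencies $O(N)$ we have $V\sim K^{\al-1}$, and $\rho=0$ on resonant quadruples. On each $K$-cell, Lemma \ref{tri}(i) gives the factor $K^{\ep/2}K^+K^{1-\al-2\sigma-r}$. There are $O(\tau_N/\tau_K)$ such cells. Hence
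\begin{equation}\label{tail}
\|\chi_JP_{\ls N}\cN_K(u)\|_{Y_N}\ls\tau_NK^{\sigma-r-\ep/3}\|u\|_{F^\sigma}^2\|u\|_{F^r}.
\end{equation}
For $r=\sigma$ this holds with three different inputs, and it holds for any bounded symbol that vanishes on these resonant quadruples. These terms are acceptable in all three estimates.

Now let all frequencies be $O(N)$. Lemma \ref{tri}(iv), with two inputs in $F^{s_0}$, gives the factor $(\tau_N\Lambda_N)^{1/2}N^{\ep/2}N^+\le N^{-3\ep}$. This proves \eqref{b}. It also proves \eqref{a}, if we measure the input of highest frequency in $F^r$.

For \eqref{c}, let $\varphi$ be the symbol of $P_N^2$. After symmetrization, $\frac d{dt}\|P_Nu\|_2^2$ is a quartic form whose symbol is a multiple of $\rho\,\Omega_\varphi$. We have $|\Omega_\varphi|\ls N^{1-\al}V\one_{kk'\ne0}$. Unless $N\sim N_0$, at least two frequencies are $\gtrsim N$. By Lemma \ref{tri}(i), each $N$-cell contributes $\tau_NN^{-2r-\ep/3}\|u\|_{F^\sigma}^2\|u\|_{F^r}^2$. Summing over cells proves \eqref{c}.

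For the last assertion, use \eqref{tail} for $K>K_1$. By Bernstein's inequality the remaining terms are $O(T^{1/2}K_1^C)$. Let $T\to0$ and then $K_1\to\infty$.
\end{proof}

\begin{cor}\label{bounds}
For $R>0$ there is $T_0\in(0,1]$ with the following property. Let $u,u'$ be smooth solutions with data of $H^s$ norm at most $R$, and let $T\le T_0$. Then, with $N_0=1$, we have $\|u\|_{F^s}+\|u\|_{L^\infty H^s}\ls_R1$ and
\begin{gather}
\|P_{>N}u\|_{L^\infty H^s}\ls_R\|P_{>N}u(0)\|_{H^s}+N^{-\ep/6},\label{equi}\\
\|u-u'\|_{F^\sigma}\ls\sup_NN^\sigma\|P_N(u-u')\|_{L^\infty L^2}.\label{diff}
\end{gather}
If $\al>\frac32$, then $\|u\|_{L^\infty([0,T];H^s)}\le C(R,T)$ for every $T$.
\end{cor}

\begin{proof}
By \eqref{lin} and Proposition \ref{apr}, for $r=s_0$ and $r=s$,
\[
\|u\|_{F^r}\ls\sup_NN^r\|P_Nu(0)\|_2+\kappa\,(\|u\|_{F^{s_0}}+\|u\|_{F^{s_0}}^2)\|u\|_{F^r}.
\]
Here $\kappa\ls(1+T)^{1/2}N_0^{-\ep/6}$, and $\kappa\to0$ as $T\to0$ if $N_0=1$. For small $T$, a continuity argument in $T$ bounds the $F^{s_0}$ norm, and then the $F^s$ norm. Summing \eqref{c} gives the $H^s$ bound and \eqref{equi}. The bound \eqref{diff} follows from \eqref{lin} and \eqref{b}.

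If $\al>\frac32$, then $s_0\le0$. So for $r=s_0$ the data term is $O(R)$ uniformly in $N_0$. Given $T$, we take $N_0$ large and argue in the same way.
\end{proof}

\section{Stability of the Integrable Flows}

In this section $\M$ is $\R$ or $\R/\ell\mathbb Z$ with $\ell\ge1$. For the line we set $\ell=\infty$. Given $q\in H^1(\M)$, consider the self-adjoint operator on $L^2(\R;\mathbb C^2)$
\[
L=\sigma_3D+\sQ,\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\sQ=\begin{pmatrix}0&q\\\bar q&0\end{pmatrix}.
\]
Let $\cH$ be the space of $2\times2$ matrix kernels with norm
\[
\|X\|^2=\int_\M\int_\R|X(x,y)|^2\,dy\,dx,
\]
and let $\la\cdot,\cdot\ra$ be the real part of its inner product. In the periodic case we require $X(x+\ell,y+\ell)=X(x,y)$. Bounded operators (commuting with translation by $\ell$, in the periodic case) act boundedly on $\cH$ from either side.

\begin{lem}\label{dirac}
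The kernel of $E_r=e^{irL}$ is supported in $|x-y|\le|r|$. The operator $\sK_r=E_r-e^{ir\sigma_3D}$ satisfies
\[
\sup_x\|\sK_r(x,\cdot)\|_{L^2}+\sup_y\|\sK_r(\cdot,y)\|_{L^2}\ls\|q\|_2(1+|r|/\ell)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $f(r)=E_rf_0$ with $r>0$. Then $\partial_r|f|^2=\partial_x(|f_1|^2-|f_2|^2)$, which gives finite propagation speed. Integrating this identity on one side of a characteristic gives
\[
2\int_0^r|f_2(r',x+r-r')|^2dr'\le\|f_0\|_2^2.
\]
Also $(\sK_rf_0)_1(x)=i\int_0^r(qf_2)(r',x+r-r')\,dr'$. By Cauchy--Schwarz this is at most $\|q\|_{L^2(x,x+r)}\|f_0\|_2$. The second component and the case $r<0$ are similar, and $\sK_r^*=\sK_{-r}$.
\end{proof}

Let $\omega\in C_c^\infty(\R)$ be real, with $\int\omega=0$. All constants are uniform for $\omega$ in a bounded subset of $C_c^\infty$. Define a real function $\beta$ by inverting the Hilbert transform in
\[
\omega(\xi)=\frac2\pi\,\mathrm{p.v.}\!\int\frac{\beta(\lambda)}{\lambda-\xi/2}\,d\lambda.
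\]
Then $\beta$ and its derivatives are $O(\la\lambda\ra^{-2})$. Moreover $\beta(\lambda)=\int\widehat\beta(r)e^{ir\lambda}dr$, with $\widehat\beta$ bounded and rapidly decreasing. Since $(L\pm i)^{-1}$ maps $L^2$ to $H^1$, the kernel of $\beta(L)$ is bounded and continuous. We define
\[
\cV_\omega(q)(x)=4\,\beta(L)_{12}(x,x).
\]
This is linear in $\omega$.

\begin{lem}\label{expand}
On $\{\|q\|_2<3\}$, the map $\cV_\omega$ is $C^1$ from $H^1$ to $H^1$. It satisfies $\|\cV_\omega(q)\|_{H^1}\ls\|q\|_{H^1}$ and $\operatorname{Im}\int\bar q\,\cV_\omega(q)=0$. Moreover,
\[
\cV_\omega(q)=\omega(D)q+T_{c_\omega}(q)+\cV_\omega^{(5)}(q),\qquad\|d\cV_\omega^{(5)}(q)w\|_2\ls\|q\|_\infty^4\|w\|_2,
\]
with $\cV^{(5)}_\omega(0)=0$.
\end{lem}

\begin{proof}
Let $R(z)=(L-z)^{-1}$. By the Helffer--Sj\"ostrand formula, $\beta(L)=\int R(z)\,d\mathfrak m(z)$. The measure $\mathfrak m$ lives in $|\operatorname{Im}z|\le1$ and integrates any prescribed negative power of $|\operatorname{Im}z|$. By Lemma \ref{dirac}, the functions $R(x,\cdot)$ and $R(\cdot,y)$ have $L^2$ norm $O(|\operatorname{Im}z|^{-2})$. In particular $\|RW\|\ls|\operatorname{Im}z|^{-2}\|W\|_{L^2(\M)}$ for a multiplication operator $W$.

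The $n$th derivative of $R$ is a sum of terms $\pm RW_1R\cdots W_nR$. Hence, for each fixed $n\ge1$,
\[
\|d^n\cV_\omega(q)[w_1,\dots,w_n]\|_2\ls\|w_1\|_2\prod_{j>1}\|w_j\|_\infty.
\]
The map $\cV_\omega$ is odd and commutes with translations. This gives the $H^1$ statements and the bound for the Taylor remainder.

Let $g$, $\tilde g$ and $\Gamma_z$ be the values of $R_{12}$, $R_{21}$ and $\operatorname{tr}R$ on $x=y$. The equations $(L-z)R=R(L-z)=1$ give
\[
(D-2z)g=-q\Gamma_z,\qquad(D+2z)\tilde g=\bar q\Gamma_z,\qquad D\Gamma_z=2(\bar qg-q\tilde g).
\]
The last identity shows that $\operatorname{Im}\int\bar q\,\cV_\omega(q)=0$.

At $q=0$ we have $\Gamma_z=\Gamma^0:=i\operatorname{sgn}\operatorname{Im}z$. Put $p_j=\xi_j-2z$. Iterating the identities, we find that the linear part of $g$ has symbol $g_1(\xi)=-\Gamma^0/(\xi-2z)$, and the quadratic part of $\Gamma_z$ has symbol $2\Gamma^0/(p_1p_2)$. The symmetrized cubic symbol of $g$ is therefore
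\[
-\Gamma^0\frac{p_1+p_3}{p_1p_2p_3p_4}=c_{g_1},
\]
where we used $p_1p_3-p_2p_4=kk'$. Finally $4\int g_1\,d\mathfrak m=\omega$ by the definition of $\beta$.
\end{proof}

\begin{prop}\label{stab}
Let $0<\eta\le M\le1$, $\eta\ell\ge1$ and $\eta M\mathsf T\ls1$. For $j=1,2$, let $q_j\in C([0,\mathsf T];H^1)$ solve $i\partial_tq_j=\cV_\omega(q_j)+e_j$, where $e_j\in L^1H^1$ and
\[
\|q_j(0)\|_2\le M^{1/2},\qquad\|e_j\|_{L^1L^2}\le\eta M^{-1/2}.
\]
Then
\[
\|q_1-q_2\|_{L^\infty L^2}\ls\frac M\eta\big(\|q_1(0)-q_2(0)\|_2+\|e_1-e_2\|_{L^1L^2}\big).
\]
\end{prop}

\begin{proof}
Interpolate the data and the forcing linearly, with a parameter $\theta\in[0,1]$. By Lemma \ref{expand} the corresponding solutions $q$ exist on $[0,\mathsf T]$, are $C^1$ in $\theta$, and satisfy $\|q\|_2\le2M^{1/2}$. It suffices to estimate $w=\partial_\theta q$. Put $W=\partial_\theta\sQ$.

\smallskip
\emph{Step 1: trace bounds.}
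Write $X=X^d+X^o$ for the diagonal and off-diagonal parts of a matrix. The operator $\cA X=[L,X]$ is self-adjoint on $\cH$. It equals $\cA_0+[\sQ,\cdot\,]$, where
\[
\cA_0X=-i\sigma_3(\partial_x+\partial_y)X^d-i\sigma_3(\partial_x-\partial_y)X^o.
\]
Let $\cD$ be the common domain of $\cA$ and $\cA_0$, with norm $\|X\|_\eta^2=\|X\|^2+\eta^{-2}\|\cA X\|^2$. For $X\in\cD$, the part $X^o$ has a trace on $x=y$. Hence $W\in\cD^*$. Let $\Sigma$ be multiplication of the kernel by $\operatorname{sgn}(x-y)$. Then
\begin{equation}\label{jump}
\cA\Sigma X=\Sigma\cA X+\Theta X\qquad(X\in\cD),
\end{equation}
where $\Theta X$ is the operator of multiplication by $-4i\sigma_3X^o(x,x)$.

Set $[X]=\operatorname{ess\,sup}_r\|X(x+r,x)\|_{L^2_x(\M)}$ and $\mathcal GX=i(\eta-i\cA_0)^{-1}[\sQ,X^o]$. The operator $\mathcal G$ acts separately on each line $x-y=r$, so it commutes with $\Sigma$. We claim that for $X\in\cD$,
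\begin{equation}\label{trace}
[X^o]+[\mathcal GX]+\sup_x\|X(x,\cdot)\|_{L^2}+\sup_y\|X(\cdot,y)\|_{L^2}\ls M^{1/2}\|X\|_\eta.
\end{equation}
Let $F=(\eta-i\cA)X$, so that $\|F\|=\eta\|X\|_\eta$. Put $X_0=(\eta-i\cA_0)^{-1}F$. Then $X=\int_0^\infty e^{-\eta r}E_rFE_{-r}\,dr$, and
\[
X-X_0=\int_0^\infty e^{-\eta r}\big(\sK_rFE_{-r}+e^{ir\sigma_3D}F\sK_{-r}\big)\,dr.
\]
Lemma \ref{dirac} and Cauchy--Schwarz give $[X-X_0]\ls\eta^{-1}M^{1/2}\|F\|$. We have $(X-X_0)^d=\mathcal GX$. Solving the transport equation for $X_0^o$ gives $[X_0^o]\ls\eta^{-1/2}\|F\|$. Since $\eta\le M$, this bounds the first two terms in \eqref{trace}.

For the third term, split only the left factor $E_r$ in the formula for $X$. The term with $\sK_r$ contributes $\eta^{-1}M^{1/2}\|F\|$. The free term contributes
\[
\sum_\pm\int_0^\infty e^{-\eta r}\|F(x\pm r,\cdot)\|_{L^2}\,dr\ls\eta^{-1/2}\|F\|.
\]
Here we used $\eta\ell\ge1$. The fourth term is symmetric.

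\smallskip
\emph{Step 2: the metric.}
Let $U=(\eta-i\cA)^{-1}W\in\cH$. Define $X^\top(x,y)=\sigma_1X(y,x)^T\sigma_1$, where $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. This is a unitary involution which anticommutes with $\cA$ and fixes $W$. It satisfies $(X^\top)^o(x,y)=X^o(y,x)$. Write $U=A+iB$ with $A^\top=A$ and $B^\top=-B$. Then
\begin{equation}\label{AB}
\eta A+\cA B=W,\qquad\cA A=\eta B.
\end{equation}
Our metric is
\[
\cQ=\|A\|^2+\|B\|^2=\eta^{-1}\la W,A\ra.
\]

For $q=0$, the solution $B$ is
\[
B_0=\tfrac i4\sigma_3\operatorname{sgn}(x-y)e^{-\eta|x-y|/2}W(\tfrac{x+y}2),
\]
and $\Sigma B_0\in\cD$. In general $B-B_0\in\cD$. This difference is odd under $\top$, so its off-diagonal trace vanishes. Hence $A':=\Sigma B\in\cD$. Apply \eqref{jump} to $A'$ and compare with \eqref{AB}. This gives
\begin{equation}\label{Aprime}
\Theta A'=W,\qquad\cA A'=-\eta\Sigma A.
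\end{equation}
In particular $\|A\|_\eta^2=\|A'\|_\eta^2=\cQ$. From \eqref{trace}, $\Theta A'=W$ and $\eta\cQ=\la W,A\ra$, we get
\begin{equation}\label{equiv}
M^{-1/2}\|w\|_2\ls\cQ^{1/2}\ls\eta^{-1}M^{1/2}\|w\|_2.
\end{equation}
Since $W^d=0$, we also have $U^d=\mathcal GU=\mathcal GA+i\Sigma\mathcal GA'$. Thus \eqref{trace} gives
\begin{equation}\label{strip}
[A]+[B]\ls M^{1/2}\cQ^{1/2}.
\end{equation}

\smallskip
\emph{Step 3: evolution of the metric.}
Differentiate the first equation of \eqref{AB} in time and pair it with $A$. Using the second equation, we get
\begin{equation}\label{Qdot}
\tfrac\eta2\dot\cQ=\la\dot W-[\dot\sQ,B],A\ra.
\end{equation}
The forcing $e$ and its derivative $\partial_\theta e$ contribute, by \eqref{trace},
\[
O\big(M^{1/2}\|e\|_2\cQ+M^{1/2}\|e_1-e_2\|_2\cQ^{1/2}\big).
\]
It remains to treat the unforced terms, for which $\dot\sQ=\Theta\beta(L)$.

Let $P=\Sigma\beta(L)$. The kernel of $\beta(L)$ is bounded. By finite propagation speed, its block between two unit intervals at distance $n$ has norm $O(n^{-2})$. Hence $P$ is bounded and skew-adjoint. The identity \eqref{jump} is local, so it applies to $\beta(L)$ and gives $\dot\sQ=[L,P]$. Thus $[\,\cdot\,,P]$ is skew on $\cH$ and bounded on $\cD$ and $\cD^*$.

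Next, $\partial_\theta\beta(L)=\cB W$, where
\[
\cB X=i\int\widehat\beta(r)\int_0^rE_{r'}XE_{r-r'}\,dr'dr.
\]
The operator $\cB$ is the divided difference of $\beta$, evaluated at left and right multiplication by $L$. So it is bounded and self-adjoint on $\cH$, and commutes with $\cA$. The resolvent formula shows that $\cB W\in\cD$, with $\cA\cB W=[\beta(L),W]$. By \eqref{jump},
\[
\dot W=\Theta\cB W=\cA\Sigma\cB W+[W,P].
\]
By \eqref{AB} and the Jacobi identity,
\[
\la[W,P]-[[L,P],B],A\ra=\la\eta[A,P]+\cA[B,P],A\ra=\eta\la[A,P],A\ra+\eta\la[B,P],B\ra=0.
\]
So \eqref{Qdot} reduces to $\frac12\dot\cQ=\la\cB W,A'\ra$. Insert $W=\eta A+\cA B$ and use \eqref{Aprime}. We obtain
\[
\dot\cQ=2\eta\,\la(\Sigma\cB-\cB\Sigma)A,B\ra.
\]
The commutator of $\Sigma$ with $X\mapsto E_{r'}XE_{r-r'}$ has norm at most $2$. By finite propagation speed, this commutator and its adjoint annihilate kernels supported in $|x-y|>|r|$. So \eqref{strip} gives
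\[
|\dot\cQ|\ls\eta M\cQ\int r^2|\widehat\beta(r)|\,dr\ls\eta M\cQ.
\]

Including the forcing, we have shown that
\[
|\dot\cQ|\ls\big(\eta M+\eta^{-1}M^{1/2}\|e\|_2\big)\cQ+\eta^{-1}M^{1/2}\|e_1-e_2\|_2\cQ^{1/2}.
\]
The coefficient of $\cQ$ has integral $O(1)$. Gronwall's inequality and \eqref{equiv} finish the proof.
\end{proof}

\section{Normal Form}

Let $u_1,u_2$ be as in Corollary \ref{bounds}, with $T\le T_0$, and let $w=u_1-u_2$. From now on $N_0=1$, and constants may depend on $R$. This section proves the following estimate.

\begin{prop}\label{block}
For every sufficiently large real $N$,
\[
\|\one_{[N,1.01N]}(D)w\|_{L^\infty L^2}\ls\Lambda_NN^{-\sigma}\|w(0)\|_{H^\sigma}+N^{-\sigma-9\ep}\|w\|_{F^\sigma}.
\]
\end{prop}

Write $\tau=\tau_N$, $X=X_N$, $Y=Y_N$, $h=N^{\al-2}$ and $\delta=N^{-20/\ep}$. Below, $J$ runs over the $O(1/\tau)$ $N$-cells for which $\chi_J$ does not vanish on $[0,T]$. Put $\|F\|_\cY=\sum_J\|\chi_JF\|_Y$.

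\subsection*{Choice of the block}
We cut the frequency axis at two points near which the solutions have little mass. Let $v_0=cN^{\al-1}$ with $c$ small, and put
\[
E(v)^2=N^{1-\al-2\sigma+\ep/20}\,v.
\]
Let $w_j=u_j-P_{\le N/100}u_j$, so that $\|w_j\|_{F^\sigma}\ls N^{\sigma-s_0}$.

\begin{lem}\label{cut}
There are non-integers $\xi_-\in[0.99N,N]$ and $\xi_+\in[1.01N,1.02N]$ with the following property. Let $d(\xi)=\min_\pm|a'(\xi)-a'(\xi_\pm)|$ and $\Pi_v=\one_{d\le v}(D)$. Then, for $\delta\le v\le v_0$ and $\mathsf w\in\{w,w_1,w_2\}$,
\[
\|\Pi_vu_j\|_{(N)}\ls E(v),\qquad\tau\sum_J\|\Pi_v\psi_J\mathsf w\|_X\ls E(v)\|\mathsf w\|_{F^\sigma}.
\]
\end{lem}

\begin{proof}
For a set $O$ of velocities, let $\Pi_O$ be the corresponding Fourier projection. It suffices to consider $v=2^{-n}v_0\ge\delta/2$. Let $u$ be $u_1$ or $u_2$. Let $\cN^v$ be the part of $\cN(u)$ with $v<V\le2v$ if $v<v_0$, and with $V>v_0$ if $v=v_0$.

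Tile $a'([0.9N,1.1N])$ by intervals $O$ of length $v$. Call $O$ light if $\|\Pi_{5O}u\|_{(N)}\le3E(v)$, and let $\mathcal L_v$ be the union of the light intervals. For light $O$, Lemma \ref{tri}(i) gives
\[
\|\Pi_O\chi_J\cN^v\|_Y\ls\tau N^{-\ep/3}E(v).
\]
For $v=v_0$ we also use \eqref{tail} here. Define a measure on $a'([0.9N,1.1N])$ by
\[
\varrho(O)=\|\Pi_Ou(0)\|_2^2+\frac{N^{\ep/2}}\tau\sum_{v,J}\|\Pi_{O\cap\mathcal L_v}\chi_J\cN^v\|_Y^2+\tau\sum_J\frac{\|\Pi_O\psi_J\mathsf w\|_X^2}{\|\mathsf w\|_{F^\sigma}^2},
\]
summed over the choices of $u$ and of $\mathsf w\ne0$. Its total mass is $O(N^{-2\sigma})$.

By the weak $(1,1)$ maximal inequality, each of the two prescribed intervals contains a non-integer $\xi_*$ such that
\[
\varrho(O_v)\ls N^{-\ep/20}E(v)^2\quad\text{for all }v>0,\qquad O_v=[a'(\xi_*)-v,\ a'(\xi_*)+v].
\]
The bound for $\mathsf w$ follows by Cauchy--Schwarz.

We prove $\|\Pi_{O_v}u\|_{(N)}\le E(v)$ by downward induction on the dyadic scale $v$. For $v\sim v_0$ it holds because $N^{-\sigma}=o(E(v_0))$. Suppose that it holds at all scales larger than $v$. A tile $O$ of length $v'\ge v$ that meets $O_{2v}$ satisfies $5O\subset O_{8v'}$, so it is light. By Cauchy--Schwarz in $J$,
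\begin{equation}\label{far}
\sum_{v'\ge v}\|\Pi_{O_{2v}}\cN^{v'}\|_\cY\ls N^{-\ep/5}E(v).
\end{equation}

Let $\varphi$ be a function of the velocity with Lipschitz constant $1/v$ and $\one_{O_v}\le\varphi\le\one_{O_{2v}}$. Consider $\frac d{dt}\int\varphi|\widehat u|^2$. By \eqref{far}, the part with $V>v$ has time integral $O(N^{-\ep/5}E(v)^2)$. In the part with $V\le v$, all velocities lie in $O_{4v}$, and the symmetrized symbol is $O(v^{-1}V\one_{kk'\ne0})$. By Lemma \ref{tri}(i), its time integral is
\[
\ls\tau^{-1}N^{\ep/2}N^+v^{-1}E(v)^4\ls N^{-\ep/3}E(v)^2.
\]
Hence $\|\Pi_{O_v}u\|_{L^\infty L^2}\ls N^{-\ep/40}E(v)$.

By Lemma \ref{tri}(iv), the part of $\Pi_{O_v}\chi_J\cN(u)$ with $V\le v$ has $Y$ norm $O(N^{-3\ep}E(v))$. Now \eqref{lin} and \eqref{far} give $\|\Pi_{O_v}u\|_{(N)}\ls N^{-\ep/40}E(v)$. For large $N$ this closes the induction.
\end{proof}

\subsection*{The correction}
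Let $I=[\xi_-,\xi_+]$, and define
\[
\mu=(h/a'')^{1/2}\one_I,\qquad f=\mu(D)u,\qquad\cC=T_{\rho c_a/h},\qquad\cE=\mu_4-h^{-1}c_a\mu_1\mu_2\mu_3,
\]
where $\mu_j=\mu(\xi_j)$. Then $(i\partial_t-a(D))f=\cC(f)+T_{\rho\cE}(u)$ on $[0,T]$. The choice of $\mu$ makes $\cE$ vanish when $k=k'=0$. Put
\[
V_*=\delta+V+\max_jd(\xi_j),\qquad\fn=\frac V{V+\max_jd(\xi_j)},\qquad p=k'c_a,\qquad p'=kc_a.
\]
Thus $\Omega_a=kp$ and $|p|+|p'|\sim V$.

If $\fn<\frac1{10}$, the four frequencies are all inside $I$ or all outside it. In the second case set $S_0=0$. In the first case regard $\cE$ as a smooth function of $(\xi_2,k,k')$, symmetric in $k$ and $k'$, and set
\[
S_0=\frac2{c_a}\int_0^1(\partial_{k'}\cE)(\xi_2,\theta k,\theta k')\,d\theta.
\]
In both cases the symmetrization of $pS_0$ in $\xi_1,\xi_3$ equals $\cE$. Take a smooth $\vartheta$ equal to $1$ near $0$ and vanishing on $[\frac1{10},1]$. Define
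\[
S=\vartheta(\fn)S_0+(1-\vartheta(\fn))\frac{2p\,\cE}{p^2+p'^2+\delta^2},\qquad\iota=k^{-1}\one_{|k|\ge N\delta},\qquad G=T_{\iota S}(u).
\]
The function $G$ has frequencies in $[0.96N,1.05N]$. We need three properties of $S$.
\begin{enumerate}
\item[(S1)] $|S|\ls1/V_*$.
\item[(S2)] Suppose that one of the pairs $(\xi_1,\xi_2)$, $(\xi_3,\xi_4)$ is translated, and that each moved velocity changes by at most $n\,d(\xi_j)$, with $n\le\frac12$. Then $S$ changes by $O(n/V_*)$.
\item[(S3)] If $\xi_3,\xi_4\in I$, then $S(\xi_2,\xi_1,\xi_4,\xi_3)=S(\xi_1,\xi_2,\xi_3,\xi_4)+O(|k|/(NV_*))$.
\end{enumerate}
Indeed, $S_0$ has size $N^{1-\al}$ and is smooth at scale $N$, while $V+\delta\sim V_*$ on the support of $1-\vartheta(\fn)$. This gives (S1).

In (S2) no frequency crosses $\xi_\pm$, so $\cE$ and $\fn$ change by $O(n)$. Also $p$ and $p'$ are differences of divided differences $\frac{a(\xi)-a(\xi')}{\xi-\xi'}$. As a function of the two velocities, this quotient is homogeneous of degree one and $C^1$ away from the origin, hence Lipschitz. So $p$ and $p'$ change by $O(nV_*)$, which gives (S2).

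The permutation in (S3) preserves $p$, $p'^2$ and $\fn$. It changes $\cE$ by $O(|k|/N)$ and $S_0$ by $O(|k|N^{-\al})$.

Differentiating $G$, we find on $[0,T]$
\begin{equation}\label{nf}
(i\partial_t-a(D))(f+G)=\cC(f)+2\cC(f,f,G)+\cC(f,G,f)+\cR,\qquad\cR=\cR_3+\cR_5.
\end{equation}
Here $\cR_3=T_m(u)$, where $m$ is the symmetrization of $\rho\cE-pS\one_{|k|\ge N\delta}$. With $\cN=\cN(u)$,
\begin{align*}
\cR_5={}&\big\{T_{\iota S}(\cN,u,u)-T_{\iota S}(u,\cN,u)\big\}\\
&+\big\{T_{\iota S}(u,u,\cN)-2\cC(f,f,G)-\cC(f,G,f)\big\}.
\end{align*}
We regard $G$ and $\cR$ as polynomial expressions in $u$, and set $\cR=0$ outside $[0,T]$.

\begin{lem}\label{error}
We have
\begin{align*}
\|G(u_1)-G(u_2)\|_{(N)}+\|\cR(u_1)-\cR(u_2)\|_\cY&\ls\tau\|w\|_{F^\sigma},\\
\|G(u_j)\|_{(N)}+\|\cR(u_j)\|_\cY&\ls\tau N^{-s_0}.
\end{align*}
\end{lem}

\begin{proof}
The proof of the first estimate uses only the $F^\sigma$ bounds and Lemma \ref{cut}. So it also applies to the pair $u_j$, $P_{\le N/100}u_j$. Since $G$ and $\cR$ vanish on the latter function, the second estimate follows from the first. We expand each difference so that one input is $w$ and the others are $u_1$ or $u_2$.

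\smallskip
\emph{Step 1: the cubic terms.}
We call a trilinear operator a vertex, and decompose it into dyadic regions $N+\max|\xi_j|\sim K$, $V_*\sim v$. Either $K\sim N$ and $\delta\ls v\ls N^{\al-1}$, or $K\gg N$ and $v\sim K^{\al-1}$. Put $E_K(v)=E(v)$ in the first case, and $E_K(v)=K^{-\sigma}$ in the second.

By Lemma \ref{cut}, on an $H$-cell with $H\ge K$, an input $u_j$ of such a vertex has $X_H$ norm $\ls H^+E_K(v)$. From \eqref{tau},
\begin{equation}\label{vertex}
K^{\ep/2}v^{-1}E_K(v)^2\big(K^{-\sigma}+E_K(v)\big)\ls\tau_KK^{-2\ep/5}.
\end{equation}
By (S1) and Lemma \ref{tri}(ii), a dyadic piece of $G(u_1)-G(u_2)$ therefore has norm $\ls\tau_KK^{-\ep/3}\|w\|_{F^\sigma}$ on each $K$-cell. Sum over the $O(\tau/\tau_K)$ cells in an $N$-cell, and then over $v$ and $K$. This proves the bound for $G$.

The symbol $m$ of $\cR_3$ is bounded and vanishes on resonant quadruples. It is $O(\delta)$ unless $0<\min(|k|,|k'|)\le N\delta^{1/2}$. By Cauchy--Schwarz at fixed time, the frequencies below $K_1=N^{3/\ep}$ contribute $O(K_1^2\delta^{1/2}\|w\|_{F^\sigma})$. By \eqref{tail}, the higher ones contribute $O(K_1^{-\ep/3}\|w\|_{F^\sigma})$. Both are $O(N^{-1}\|w\|_{F^\sigma})$, which suffices.

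\smallskip
\emph{Step 2: the quintic symbol.}
Each of the five terms in $\cR_5$ is a tree with two vertices, joined by an internal frequency $\xi'$. One vertex has symbol $\iota S$ and parameters $K,V_*$. The other is $\cN$ or $\cC$. We call it the cubic vertex, and denote its parameters by $K',V',V_*',\fn'$. Put $K_1=N+|\xi'|$.

We claim that the symbol of $\cR_5$ is bounded by a sum of symbols of such trees, each of one of the types
\begin{equation}\label{types}
\text{(I)}\ \ \frac{|\iota|}{V_*}\,\fn'\,\one_{\rm nonres},\qquad
\text{(II)}\ \ \frac{|\iota|}{V_*}\,\one_{\rm res}\one_{K'\ls K},\qquad
\text{(III)}\ \ \frac{K_1^{\al-2}}{V_*V_*'}.
\end{equation}
The indicators refer to resonance of the cubic vertex. Type (II) occurs only on $\T$.

A tree with $\fn'\gtrsim1$ is already of type (I), because $\rho=0$ on resonant quadruples with $V'>0$. Whenever we use cancellation below, all trees involved have $K'\ls K$. So we may then replace $\rho$ by $1$ at the cost of terms of type (II).

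Let $r(\xi)=\min_\pm|\xi-\xi_\pm|$. Then $d(\xi)\sim r(\xi)(N+r(\xi))^{\al-2}$. A small value of $\fn'$ means that the frequencies of the cubic vertex lie within a small multiple of $r(\xi')$ from $\xi'$.

Consider the first bracket in $\cR_5$. Label the inputs of $\cN$ by $(\zeta_1,\zeta_2,\zeta_3)$ in the first tree, and by $(\zeta_2,\zeta_1,\zeta_4)$ in the second. Put $l=\zeta_1-\zeta_2$. Both trees have $k=\zeta_3+l-\zeta_4$. Apart from the factors $\rho$, the symbol is
\[
\iota\,\big\{S(\zeta_3+l,\zeta_4,\xi_3,\xi_4)-S(\zeta_3,\zeta_4-l,\xi_3,\xi_4)\big\}.
\]
If both cubic vertices have $\fn'\gtrsim1$, we are done. If one has small $\fn'$, then $|l|\ll r(\zeta_3)$ or $|l|\ll r(\zeta_4)$. So the two values of $V_*$ are comparable, and $K'\ls K$ in both trees. If the other vertex has $\fn'\gtrsim1$, we bound both terms by the majorant of that other tree. If both values of $\fn'$ are small, we use (S2). In each case we obtain types (I) and (II).

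Now consider the second bracket. Call the inputs $\xi_1,\xi_2,\zeta_1,\zeta_2,\zeta_3$, and the output $\xi=\zeta_3+l+k$. Apart from the factors $\rho$, and since $\iota$ is odd, the symbol is $\iota$ times
\[
S(\xi_1,\xi_2,\xi-k,\xi)-2m_1S(\xi_1,\xi_2,\zeta_3,\zeta_3+k)+m_2S(\xi_2,\xi_1,\zeta_2,\zeta_2-k),
\]
where
\[
m_1=h^{-1}c_a(\zeta_1,\zeta_2,\zeta_3+k)\mu(\zeta_1)\mu(\zeta_2),\qquad m_2=h^{-1}c_a(\zeta_1,\zeta_2-k,\zeta_3)\mu(\zeta_1)\mu(\zeta_3).
\]
Let $\Delta=\max|\zeta_i-\zeta_j|$. Suppose first that $\Delta+|k|\le c\,r(\xi)$, with $c$ small. If $\xi\notin I$, all three terms vanish. If $\xi\in I$, then $m_1$ and $m_2$ equal $1+O((\Delta+|k|)/N)$. Since $1-2+1=0$, properties (S2) and (S3) bound the symbol by
\[
\frac{|\iota|}{V_*}\,\frac{\Delta+|k|}{r(\xi)}.
\]
We have $\Delta/r(\xi)\ls\fn'$ for the first tree. Also $V_*'\sim h\,r(\xi)$, because $r(\xi)\ge|k|\ge N\delta$. So this bound has the form \eqref{types}.

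Suppose next that $\Delta+|k|>c\,r(\xi)$. We estimate the three trees separately, and need only consider a tree with $\fn'\ll c$. Each of $\zeta_1,\zeta_2,\zeta_3,\xi$ is then a frequency of the cubic vertex, or equals $\xi'\pm k$. If $|k|\ll c\,r(\xi')$, we would be in the previous case. Hence $|k|\gtrsim r(\xi')+N\delta$. This gives $|\iota|\ls K_1^{\al-2}/V_*'$, so the tree has type (III). The claim is proved.

\smallskip
\emph{Step 3: summation.}
Localize both vertices dyadically, with $V_*\sim v$ and $V_*'\sim v'$. Let $H=\max(K,K')$, and restrict to an $H$-cell. Trees of types (I) and (III) map $X_H^5$ to $Y_H$ with norm
\begin{equation}\label{tree}
\ls H^+\,\frac{K^{\ep/2}}v\,\frac{K'^{\ep/2}}{v'}.
\end{equation}
For type (I) with $V_*'>2\delta$, we have $\fn'\ls V'/v'$, and we compose parts (i) and (ii) of Lemma \ref{tri}. If $V_*'\le2\delta$, then $K'\sim N$ and $1/v'\ge N$, so part (iv) can replace part (i). For type (III), take the test function in $X_H$ as in the proof of Lemma \ref{tri}(i). Then apply Cauchy--Schwarz in the internal variable, and part (iii) to each vertex.

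In type (II), the resonant vertex is bounded on $L^2_x$ at fixed time. So it maps $X_H^3$ to $Y_H$ with norm $O(\tau_H)$.

Put
\[
\theta_J=\|w\|_{F^\sigma}+\sum_{v}\frac{\|\Pi_v\psi_Jw\|_X}{E(v)},
\]
where $v$ is dyadic and $\delta\le v\le v_0$. By Lemma \ref{cut}, $\tau\sum_J\theta_J\ls N^+\|w\|_{F^\sigma}$. On an $H$-cell in the support of $\chi_J$, the input $w$ obeys the same bound as the inputs $u_j$, multiplied by $\theta_J$.

One vertex has three external inputs and the other has two. By \eqref{vertex} and \eqref{tree}, a tree of type (I) or (III) contributes on this cell at most
\[
H^+\theta_J\,\tau_K\tau_{K'}(KK')^{-2\ep/5}\ls\theta_J\,\tau\tau_H\,H^{-2\ep/5}H^+.
\]
The last bound also holds for type (II), where $\sigma=0$ and $K\sim H$. There are $O(\tau/\tau_H)$ cells for each $J$, and $O(H^+)$ choices of the other dyadic parameters. Summing over $H\gtrsim N$ and over $J$ gives $O(\tau\|w\|_{F^\sigma})$.
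\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
For each solution, set
\[
z=-i\sum_J\psi_J\int_0^te^{-i(t-t')a(D)}\chi_J\cR\,dt',\qquad\mathsf q=f+G-z.
\]
The function $\mathsf q$ has frequencies in $[0.9N,1.1N]$, and $\|\mathsf q\|_{(N)}\ls N^{-s_0}$. By \eqref{duh}, both $\sum_J\|\psi_Jz\|_X$ and $\|(i\partial_t-a(D))z-\cR\|_{L^1L^2}$ are $O(\|\cR\|_\cY)$.

Every term of $\cC(\mathsf q)-\cC(f)-2\cC(f,f,G)-\cC(f,G,f)$ contains a factor $z$ or two factors $G$. By Lemma \ref{tri}(iv), on each cell $\cC$ maps functions in $X$ of frequency $\sim N$ into $L^1L^2$, with norm $O(N^{2s_0})$. Therefore \eqref{nf} and Lemma \ref{error} give
\[
i\partial_t\mathsf q_j=a(D)\mathsf q_j+\cC(\mathsf q_j)+\mathsf e_j,
\]
with
\[
\|\mathsf e_j\|_{L^1L^2}\ls\tau N^{-s_0},\qquad\|\mathsf e_1-\mathsf e_2\|_{L^1L^2}\ls\tau N^{-\sigma}\|w\|_{F^\sigma}.
\]

Rescale by $\mathsf q_j(t,x)=N^{\al/2}q_j(N^\al t,Nx)$. This multiplies the $L^2$ norms, and the $L^1L^2$ norms of the forcing, by $N^{(1-\al)/2}$. Set
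\begin{gather*}
M=CN^{1-\al-2s_0},\qquad\eta=N^{2s_0-1},\qquad\mathsf T=N^\al T,\\
\mathsf D=N^{\frac{1-\al}2-\sigma}\|w\|_{F^\sigma},\qquad\mathsf d=\|q_1(0)-q_2(0)\|_2.
\end{gather*}
In the periodic case $\ell=2\pi N$ and $s_0\ge0$. For a suitable $C$ and large $N$, these parameters satisfy the conditions of Proposition \ref{stab}. Moreover $M/\eta\sim\Lambda_N$ and $M\ls\tau N^{-\ep}$. By Bernstein's inequality and Lemma \ref{str},
\begin{equation}\label{qb}
\|q_j\|_{L^\infty_{t,x}}^2\ls M,\qquad\int_0^{\mathsf T}\|q_j\|_\infty^4\,dt\ls\frac{M^2N^\ep}\tau\ls\tau,\qquad\|q_1-q_2\|_{L^\infty L^2}\ls\mathsf D.
\end{equation}

Fix an admissible $\omega$ equal to $a$ on $[\frac12,2]$. By Lemma \ref{expand} and \eqref{qb},
\begin{equation}\label{model}
i\partial_tq_j=\cV_\omega(q_j)-\lambda_{q_j}(D)q_j+e_j,
\end{equation}
with $\|e_j\|_{L^1L^2}\ls\tau M^{1/2}$ and $\|e_1-e_2\|_{L^1L^2}\ls\tau\mathsf D$. The multiplier $\lambda_q$ comes from the factor $\rho$ in $\cC$, and it is zero on the line. We claim that
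\begin{equation}\label{qd}
\|q_1-q_2\|_{L^\infty L^2}\ls\Lambda_N(\mathsf d+\tau\mathsf D).
\end{equation}
On the line this is Proposition \ref{stab}, since $\tau\Lambda_N=N^{-9\ep}$.

On the circle, $\lambda_q(\xi)=\frac2\ell\la\varphi_\xi(D)q,q\ra$. Here $\varphi_\xi(\xi')$ is $c_\omega(\xi',\xi',\xi)$ multiplied by a cutoff equal to $1$ on $[\frac12,2]$. Thus $\lambda_q=O(M/\ell)$, and $\mathsf TM/\ell\ls1$. For real $\varphi\in C_c^\infty$, consider
\[
\mathsf H(q)=\la\varphi(D)q,q\ra+\tfrac12\la T_{c_\varphi}(q),q\ra.
\]
Differentiate it along \eqref{model}. The quadratic terms vanish, and so does the pairing of $\lambda_q(D)q$ with $\varphi(D)q$. The quartic terms coming from $\cV_\omega$ cancel, because $c_\omega\Omega_\varphi=c_\varphi\Omega_\omega$. What remains is
\[
O\big(M\|q\|_\infty^4+M^3/\ell+M^{1/2}\|e\|_2\big),
\]
with the corresponding Lipschitz bound. The quartic part of $\mathsf H$ is $O(M^2)$. By \eqref{qb}, the quantities
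\[
\kappa_j(t)=\la\varphi(D)q_j(t),q_j(t)\ra-\la\varphi(D)q_j(0),q_j(0)\ra
\]
therefore satisfy $|\kappa_j|\ls\tau M$ and $|\kappa_1-\kappa_2|\ls\tau M^{1/2}\mathsf D$. We apply this with $\varphi=\varphi_\xi$, uniformly in $\xi\in[\frac12,2]$.

Choose an admissible $\tilde\omega$ equal to $\omega-\lambda_{q_1(0)}$ on $[\frac12,2]$, with $\tilde\omega-\omega=O(M/\ell)$ in $C_c^\infty$. The nonlinear part of $\cV_{\tilde\omega-\omega}$ has Lipschitz constant $O(M^2/\ell)$ between $q_1$ and $q_2$. Hence $i\partial_tq_j=\cV_{\tilde\omega}(q_j)+\tilde e_j$, with
\[
\|\tilde e_j\|_{L^1L^2}\ls\tau M^{1/2}+\mathsf d,\qquad\|\tilde e_1-\tilde e_2\|_{L^1L^2}\ls\tau\mathsf D+\mathsf d.
\]
If $\mathsf d\le cM^{1/2}/\Lambda_N$ with $c$ small, Proposition \ref{stab} gives \eqref{qd}. Otherwise \eqref{qd} is trivial.

Finally, undo the scaling. By Lemma \ref{error}, the difference $\mathsf q_1-\mathsf q_2$ equals $\mu(D)w$ up to $O(\tau\|w\|_{F^\sigma})$ in $L^\infty L^2$. Since $\mu\sim1$ on $I\supset[N,1.01N]$, the proposition follows from \eqref{qd} and \eqref{tau}.
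\end{proof}

\section{Proof of Theorem \ref{main}}

Let $u_1,u_2$ and $w$ be as in Section 5. Negative frequencies are handled by the symmetry $x\mapsto-x$. Cover each dyadic annulus by boundedly many blocks. Proposition \ref{block} then gives, for $N\ge N_1(R)$,
\[
N^\sigma\|P_Nw\|_{L^\infty L^2}\ls\Lambda_N\|w(0)\|_{H^\sigma}+N^{-9\ep}\|w\|_{F^\sigma}.
\]
Enlarge $N_1$ so that the last term can be absorbed in \eqref{diff}. For $N\le N_1$, use Duhamel's formula, \eqref{b}, and the last assertion of Proposition \ref{apr}. These give a bound of the same form, with an arbitrarily small coefficient of $\|w\|_{F^\sigma}$, once $T\le T_1(R)$. By \eqref{diff}, for every $N\ge N_1$,
\begin{equation}\label{final}
\|w\|_{F^\sigma}\ls\Lambda_N\|w(0)\|_{H^\sigma}+\|P_{>N}w\|_{L^\infty H^\sigma}.
\end{equation}

Let $\phi_n\in H^\infty$ converge to $\phi$ in $H^s$, with $\|\phi\|_{H^s}<R$, and let $u_n$ be the corresponding solutions. By \eqref{equi}, $\|P_{>N}u_n\|_{L^\infty H^s}\to0$ as $N\to\infty$, uniformly in $n$. So \eqref{final} shows that $(u_n)$ is Cauchy in $F^\sigma$. Using \eqref{equi} again, it is Cauchy in $C([0,T];H^s)$.

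Thus the solution map has a limit at every point of the ball along the dense set of smooth data. It therefore has a unique continuous extension. By \eqref{b} and \eqref{tail}, the sequences $\cN(u_n)$ and $\cN(P_{\le K}u)$ have the same distributional limit, so the limit $u$ solves the equation. On $\T$ we undo the phase factor, which depends continuously on $\phi\in L^2$.

If $\al>\frac32$, Corollary \ref{bounds} bounds the smooth solutions in $H^s$ on any interval $[0,T]$, in terms of $R$ and $T$. Finitely many applications of the local result then cover $[0,T]$. \qed

\section{Ill-posedness}

\begin{proof}[Proof of Theorem \ref{ill}]
The case $s\ge0$ is contained in Theorem \ref{main}. Let $s<0$. We use the normalization of Section 2, and the estimates of Section 3 at the regularity $L^2$.

The data $\phi_n=1+e^{inx}$ converge to $1$ in $H^s(\T)$ and are bounded in $L^2$. The renormalized solutions $u_n$ are bounded in $F^0$ on a fixed interval $[0,T_0]$, and their frequencies lie in $n\mathbb Z$. The zeroth Fourier coefficient $c_n$ of $u_n$ satisfies
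\[
i\dot c_n=-|c_n|^2c_n+r_n,\qquad c_n(0)=1,
\]
where $r_n$ consists of interactions involving a frequency of size at least $n$. By \eqref{tail} and \eqref{duh}, $\sup_t|\int_0^tr_n|\ls n^{-\ep/3}$. Hence $c_n\to e^{it}$ uniformly on $[0,T_0]$.

Since $\|\phi_n\|_2^2=4\pi$, the original solutions have zeroth coefficient $e^{-4it}c_n$, which tends to $e^{-3it}$. The solution with datum $1$ is $e^{-it}$. So the solution map is discontinuous at $1$ on every time interval.
\end{proof}

\begin{thebibliography}{00}

\bibitem{bllz} E. Brun, G. Li, R. Liu and Y. Zine, {\it Global well-posedness of one-dimensional cubic fractional nonlinear Schr\"odinger equations in negative Sobolev spaces}, arXiv:2311.13370.

\bibitem{bgt} N. Burq, P. G\'erard and N. Tzvetkov, {\it Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. {\bf126} (2004), 569--605.

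\bibitem{chkl} Y. Cho, G. Hwang, S. Kwon and S. Lee, {\it Well-posedness and ill-posedness for the cubic fractional Schr\"odinger equations}, Discrete Contin. Dyn. Syst. {\bf35} (2015), 2863--2880.

\bibitem{cp} A. Choffrut and O. Pocovnicu, {\it Ill-posedness of the cubic nonlinear half-wave equation and other fractional NLS on the real line}, arXiv:1601.02000.

\bibitem{cct} M. Christ, J. Colliander and T. Tao, {\it Instability of the periodic nonlinear Schr\"odinger equation}, arXiv:math/0311227.

\bibitem{det} S. Demirbas, M. B. Erdo\u gan and N. Tzirakis, {\it Existence and uniqueness theory for the fractional Schr\"odinger equation on the torus}, arXiv:1312.5249.

\bibitem{gh} B. Guo and Z. Huo, {\it Global well-posedness for the fractional nonlinear Schr\"odinger equation}, Comm. Partial Differential Equations {\bf36} (2010), 247--255.

\bibitem{hkv} B. Harrop-Griffiths, R. Killip and M. Vi\c san, {\it Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi {\bf12} (2024), e6.

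\bibitem{imt} M. Ifrim, R. Martinez and D. Tataru, {\it Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS}, arXiv:2608.17156.

\bibitem{it} M. Ifrim and D. Tataru, {\it Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, arXiv:2410.10052.

\bibitem{ikt} A. D. Ionescu, C. E. Kenig and D. Tataru, {\it Global well-posedness of the KP-I initial-value problem in the energy space}, Invent. Math. {\bf173} (2008), 265--304.

\bibitem{kt} H. Koch and D. Tataru, {\it A priori bounds for the 1D cubic NLS in negative Sobolev spaces}, Int. Math. Res. Not. (2007), rnm053.

\bibitem{kod} Y. Kodama, {\it Normal forms for weakly dispersive wave equations}, Phys. Lett. A {\bf112} (1985), 193--196.

\bibitem{ms} A. Megretski and N. Skouloudis, {\it Global well-posedness for the periodic fractional cubic NLS in 1D}, arXiv:2508.01204.

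\bibitem{mol} L. Molinet, {\it On ill-posedness for the one-dimensional periodic cubic Schr\"odinger equation}, Math. Res. Lett. {\bf16} (2009), 111--120.

\bibitem{ppw} M. Panthee, J. Patterson and Y. Wang, {\it On the well-posedness of the initial value problem for the MMT model}, arXiv:2601.07771.

\bibitem{sts} M. A. Semenov-Tian-Shansky, {\it What is a classical $r$-matrix?}, Funct. Anal. Appl. {\bf17} (1983), 259--272.

\bibitem{tao} T. Tao, {\it Nonlinear dispersive equations: local and global analysis}, CBMS Regional Conference Series in Mathematics 106, Amer. Math. Soc., 2006.

\bibitem{zs} V. E. Zakharov and A. B. Shabat, {\it Interaction between solitons in a stable medium}, Soviet Phys. JETP {\bf37} (1973), 823--828.

\end{thebibliography}
\end{document}
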